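# A Feynman–Kac formula for stochastic Dirichlet problems with measurable coefficients on arbitrary bounded open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Feynman–Kac formula for linear parabolic SPDEs with gradient noise, adapted coefficients and zero Dirichlet data. The coefficients are only bounded, measurable and stochastically parabolic, the domain is any bounded open set, and the formula holds almost surely at all points simultaneously. The formula of Gerencsér and Gyöngy required $C^{2+\alpha}$ leading coefficients and a $C^2$ domain, and held almost everywhere. Our main tool is a De Giorgi–Nash–Moser theorem, interior and up to the boundary, for SPDEs with bounded measurable transport noise.

## 1. Introduction and results

### 1.1. The equation

Let $(\Omega,\mathcal F,(\mathcal F_t),P)$ satisfy the usual conditions and carry independent $(\mathcal F_t)$-Wiener processes $w^1,w^2,\dots$. Repeated indices are summed. We study
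$$du=[\partial_i(a^{ij}\partial_ju)+b^i\partial_iu+cu+f]\,dt+[\sigma^{ik}\partial_iu+\mu^ku+g^k]\,dw^k \tag{1}$$
on $[0,T]\times D$, with $u_0=\psi$ and $u=0$ on $\partial D$.

We take $D$ to be an open subset of a $d$-dimensional flat torus $\mathbb T$, and identify functions and sets on $\mathbb T$ with periodic ones on $\mathbb R^d$. Fix $K,\lambda>0$. Let $\mathcal A$ be the set of tuples $\Theta=(a,\sigma,b,c,\mu,f,g)$ of predictable $\otimes$ Borel measurable functions bounded by $K$ (in $\ell_2$ for $\sigma,\mu,g$) such that
$$a^{ij}\xi_i\xi_j-\tfrac12\textstyle\sum_k|\sigma^{ik}\xi_i|^2\ge\lambda|\xi|^2\qquad(\xi\in\mathbb R^d).$$
Convergence in $\mathcal A$ means convergence in $P\otimes dt\otimes dx$-measure.

This setting covers every bounded open $D\subset\mathbb R^d$: place $D$ in a large torus, and outside $D$ set $a=\lambda I$ and everything else to zero. The *solution* is the unique adapted weak solution with paths in $C([0,T];L^2(D))\cap L^2(0,T;H^1_0(D))$.

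### 1.2. Characteristics

Call $\Theta$ *regular* if its $x$-derivatives of each order are bounded. In that case choose a regular matrix $\rho$ with $\rho\rho^*=a+a^*-\sigma\sigma^*$, and a Wiener process $\hat w$ on an auxiliary space $(\hat\Omega,\hat P)$. Put
$$\beta^j=-b^j-\partial_ia^{ij}+\sigma^{ik}\partial_i\sigma^{jk}+\rho^{ir}\partial_i\rho^{jr}+\sigma^{jk}\mu^k,\qquad \bar c=c-\sigma^{ik}\partial_i\mu^k,\qquad \bar f=f-\sigma^{ik}\partial_ig^k .$$
As in [GG], solve
$$dY=\beta(Y)\,dt-\sigma^k(Y)\,dw^k-\rho^r(Y)\,d\hat w^r, \tag{2}$$
$$d\eta=\bar c(Y)\eta\,dt+\mu^k(Y)\eta\,dw^k,\qquad dU=[\bar c(Y)U+\bar f(Y)]\,dt+[\mu^k(Y)U+g^k(Y)]\,dw^k, \tag{3}$$
with $(Y_0,\eta_0,U_0)=(y,1,0)$.

The *backward characteristic* $Z=(X,\Phi,G)$ from $(t,x)$ is defined for $s\le t$ by
$$X_s=Y_s(y),\qquad \Phi_s=\log\frac{\eta_t}{\eta_s}(y),\qquad G_s=\Big(U_t-U_s\frac{\eta_t}{\eta_s}\Big)(y),\qquad y=Y_t^{-1}(x),$$
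and by $Z_s=(x,0,0)$ for $s\ge t$. Let $Q^{t,x}_\Theta(\omega)$ be its law under $\hat P$. We write $Q[\,\cdot\,]$ for integration, and
$$\gamma=\sup\{s\in[0,t]:X_s\notin D\},\qquad\sup\emptyset=0.$$
The Feynman–Kac expression is
$$v_t(x)=Q_\Theta^{t,x}\Big[\psi(X_0)e^{\Phi_0}\mathbf 1_{\{X[0,t]\subset D\}}+G_\gamma\Big]. \tag{4}$$

### 1.3. Previous results

Without a boundary, and for smooth coefficients, the representation is classical [KR2, Ro, LM]. Flandoli and Schaumlöffel [FS] treated the Dirichlet problem with deterministic coefficients.

The most general Dirichlet formula we know for (1) is that of Gerencsér and Gyöngy [GG]. Their hypotheses are as follows.

**(GG)** The operator is $\frac12(\sigma\sigma^*+\rho\rho^*)^{ij}\partial_i\partial_j+b^i\partial_i+c$ on $\mathbb R^d$. All coefficients and data vanish outside a fixed bounded set, and $\rho\rho^*\ge\lambda I$ in a fixed neighbourhood of $\bar D$. Uniformly in $(\omega,t)$, we have $\rho,\sigma\in C^{2+\alpha}$, $b,\mu\in C^{1+\alpha}$ and $c\in C^\alpha$. The quantity $|\psi|^2_{C^\alpha}+\int_0^T(|f_t|^2_{C^\alpha}+|g_t|^2_{C^{1+\alpha}})\,dt$ is integrable.

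For a bounded $C^2$ domain they prove, for each $t$, that $u_t=v_t$ holds $dx\otimes P$-almost everywhere. They write the indicator as $\mathbf 1_{\{\gamma=0\}}$.

A pointwise formula requires continuity of $u$. The best results we know on this are the following.

- For measurable coefficients, Dareiotis and Gerencsér [DG] prove almost sure continuity at each *fixed* interior point.
- Agresti, Sauerbrey and Veraar [ASV] prove Hölder continuity on the torus, with a random exponent, when $\sigma\in C^{3+\delta}$. They list three open problems: measurable $\sigma$, a deterministic exponent, and moment bounds.
- Gerencsér [Ge] proves Hölder continuity up to the boundary of $C^1$ domains. He assumes $a\in C^{2+\nu}$, $\sigma\in C^{3+\nu}$, Hölder continuity of $\sigma$ in time, and finitely many gradient noises. The boundary Schauder theory of Du [Du] requires a compatibility condition on the noise.

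### 1.4. New results

For measurable coefficients, $\beta$, $\bar c$ and $\bar f$ are not even distributions, so (2)–(3) have no meaning. We show that the *laws* of the characteristics nevertheless have a canonical limit.

Let $\mathcal M$ be the space of continuous maps $(t,x)\mapsto Q^{t,x}$ into probability measures on $C([0,T];\mathbb R^{d+2})$ with two properties: $Z_s=(x,0,0)$ for $s\ge t$ almost surely, and shifting $x$ by a period shifts $X$ by that period. With the supremum over $(t,x)$ of the bounded Lipschitz distance, $\mathcal M$ is complete and separable. Put
$$S(Q)=\sup_{t,x}Q^{t,x}\Big[\sup_s\big(e^{2|\Phi_s|}+G_s^2\big)\Big].$$

Paths are run backwards from time $t$. We call $Q$ *strong Markov* if, for every backward stopping time $\tau\le t$, the restarted path
$$\big(X_s,\ \Phi_s-\Phi_\tau,\ e^{-\Phi_\tau}(G_s-G_\tau)\big)_{s\le\tau} \tag{5}$$
has conditional law $Q^{\tau,X_\tau}$ given $(Z_s)_{s\ge\tau}$.

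An open set $O$ satisfies the *density condition* with $\theta\in(0,1]$ if
$$|B_r(y)\setminus O|\ge\theta|B_r|\qquad\text{for all }y\notin O,\ 0<r\le1. \tag{6}$$
Bounded Lipschitz domains satisfy it, and $\mathbb R^d$ satisfies it with $\theta=1$. Hölder seminorms $[\,\cdot\,]_\kappa$ refer to the distance $|t-s|^{1/2}+|x-y|$.

**Theorem 1.**

(a) *The map $\Theta\mapsto Q_\Theta$ extends uniquely from regular tuples to a continuous map from $\mathcal A$ to $\mathcal M$-valued random variables, with convergence in probability. Almost surely, $Q_\Theta$ is strong Markov and $S(Q_\Theta)<\infty$.*

(b) *Let $\Theta\in\mathcal A$, let $D\subset\mathbb T$ be any open set, and let $\psi$ be bounded and $\mathcal F_0\otimes\mathcal B(\mathbb T)$-measurable. Almost surely, the function $v$ in (4) is locally $\kappa$-Hölder on $(0,T]\times D$, where $\kappa=\kappa(d,K,\lambda)>0$, and $v_t=u_t$ in $L^2(D)$ for all $t$. Thus $u$ has a continuous version, which almost surely equals (4) at every point of $(0,T]\times D$.*

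(c) *If $D$ satisfies (6), then almost surely $v$ is Hölder on $[\varepsilon,T]\times\bar D$ for every $\varepsilon>0$ and vanishes on $\partial D$. The exponent depends only on $d,K,\lambda,\theta$.*

The measures $Q_\Theta$ do not depend on $D$ or $\psi$. For non-regular $\Theta$, the processes $\Phi$ and $G$ are defined through their limiting joint law with $X$. Under (GG), the limit is the law of the actual characteristics, and we obtain a direct strengthening of the theorem of [GG].

**Corollary 2.** *Assume (GG), with $D$ any bounded open set. Then almost surely, for all $(t,x)\in(0,T]\times D$, the continuous version of $u$ satisfies*
$$u_t(x)=\hat{\mathbb E}\Big[(\psi\eta_t)(Y_t^{-1}(x))\,\mathbf 1_{\{X[0,t]\subset D\}}+\Big(U_t-U_\gamma\frac{\eta_t}{\eta_\gamma}\Big)(Y_t^{-1}(x))\Big].$$
*If $|\partial D|=0$, the indicator can be replaced by $\mathbf 1_{\{\gamma=0\}}$.*

To state the regularity theorem, let $O\subset\mathbb R^d$ satisfy (6) and let $B$ be a ball. A *local solution* on $I\times B$ is an adapted process $u$ with paths in $C(I;L^2(B))\cap L^2(I;H^1(B))$ such that:

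- $\zeta u\in L^2(I;H_0^1(O\cap B))$ for all $\zeta\in C_c^\infty(B)$, so that $u=0$ outside $O$;
- (1) holds against test functions in $C_c^\infty(O\cap B)$.

The coefficients obey the bounds defining $\mathcal A$, but need not be periodic.

**Theorem 3.** *There is $\kappa=\kappa(d,K,\lambda,\theta)>0$ with the following property. Let $u$ be a local solution on $[0,T]\times B$, and let $\mathcal C=[\varepsilon,T]\times B'$ with $0<\varepsilon<T$ and a ball $B'\Subset B$. Then for all $\Lambda\ge1$,*
$$\mathbb E\Big[\mathbf 1_{\{\|u\|_\infty\le\Lambda\}}\,[u]_{\kappa;\mathcal C}^{1/\kappa}\Big]\le C\Lambda^{1/\kappa},\qquad C=C(d,K,\lambda,\theta,T,\varepsilon,B,B').$$

Theorems 1 and 3 answer the three questions of [ASV] for bounded lower-order and free terms. The initial time is treated in the remark ending Section 3. For equation (1), they also remove the smoothness assumptions of [Ge].

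**Sources of ideas.** Lemmas 4 and 5 adapt the stochastic De Giorgi iteration and the logarithmic estimate of [DG]; see also [HWW]. The new step is Lemma 6, together with the iteration that follows it. Replacing a flow by random transition laws is in the spirit of Le Jan and Raimond [LR]. Lemma 7 follows the tightness argument of [SV, §1.4]. Killing by a large potential goes back to Kac.

## 2. Standard facts

**(F1) Variational theory** [KR1, Kr]. The solution exists and is unique for every open $D$. A predictable element of $L^2(\Omega\times[0,T];H_0^1(D))$ that satisfies the weak equation for almost every $(\omega,t)$ is a version of it.

If $\Theta^n\to\Theta$ in $\mathcal A$ and $\psi^n\to\psi$ in $L^2(\Omega\times D)$, then $\mathbb E\sup_t\|u^n_t-u_t\|_{L^2}^2\to0$. Indeed, $u^n-u$ solves the $n$-th equation with free terms tending to zero in $L^2(\Omega\times[0,T];H^{-1})$ and $L^2(\Omega\times[0,T];L^2(\ell_2))$, and the energy estimate applies.

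**(F2) Itô's formula** [Kr, §§3–4]. Let $u$ be a local solution with $c=\mu=0$, let $\zeta\in C_c^\infty(B)$, and let $H\in C^2(\mathbb R)$ have bounded second derivative. Assume $H'(0)=0$ unless $B\subset O$. Then
$$d\!\int\!\zeta^2H(u)=\int\!\Big[-a\nabla u\cdot\nabla(\zeta^2H'(u))+\zeta^2H'(u)(b\cdot\nabla u+f)+\tfrac12\zeta^2H''(u)|\sigma^*\nabla u+g|^2\Big]dt+dM,$$
where $dM=\big(\int\zeta^2H'(u)(\sigma^{ik}\partial_iu+g^k)\big)dw^k$ and the integrals are in $x$. By approximation this extends to $H=(\cdot-\ell)_+^2$, and $H$ may be shifted by an $\mathcal F_0$-measurable amount.

**(F3) Flows** [Ku]. For regular $\Theta$, and also under (GG), the fields $Y,\eta,U$ are jointly continuous, and the $Y_t$ are homeomorphisms with jointly continuous inverses. We need two consequences.

*Locality.* Suppose two such systems have the same coefficients on an open set. Then almost surely every piece of trajectory of one system that stays in this set is a piece of trajectory of the other. This follows from pathwise uniqueness for rational starting times and points, and then from continuity.

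*Markov property.* For deterministic $\tau$, the path (5) is exactly the characteristic from $(\tau,X_\tau)$. The characteristics from time $\tau$ are functions of $\omega$ and $\hat w|_{[0,\tau]}$. The portions of later characteristics over $[\tau,T]$ are functions of $\omega$ and the increments of $\hat w$ after $\tau$. By Fubini's theorem, for almost every $\omega$ the Markov property holds at all rational $\tau$ and for all $(t,x)$. Since the paths and the map $(t,x)\mapsto Q^{t,x}$ are continuous, dyadic approximation of stopping times gives the strong Markov property.

**(F4) The formula without boundary** [KR2, Ro, LM]. Let $\Theta$ be regular, and let $\psi$ be bounded, $\mathcal F_s$-measurable and continuous in $x$. The solution on $[s,T]\times\mathbb T$ with $u_s=\psi$ is
$$u_t(x)=Q^{t,x}_\Theta[\psi(X_s)e^{\Phi_s}+G_s].$$
We recall why, for $s=0$ and smooth $\psi$. Adding $\rho^{ir}\partial_iu\,d\hat w^r$ to (1) gives a degenerate equation with a spatially smooth solution $\mathcal U$. The Itô–Wentzell formula gives $\mathcal U_t(Y_t)=\psi\eta_t+U_t$, and $\hat{\mathbb E}\,\mathcal U$ solves (1). Continuous $\psi$ follow by mollification.

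## 3. Proof of Theorem 3

Suprema and oscillations in this section are essential ones. By $L^2$-continuity, a bound on a space-time cylinder holds on each of its time slices. We write $\|\cdot\|$ for the spatial $L^2$ norm.

In Lemmas 4–6 we assume $c=\mu=0$. If $e\ne0$ is $\mathcal F_s$-measurable and $R\le1$, then $u_{s+R^2t}(Rx)/e$ is a local solution for the rescaled noise and domain. The bounds on $a,\sigma,b$ are preserved, and the free terms become $R^2f/e$ and $Rg/e$.

Lemmas 4 and 5 also hold conditionally on $\mathcal F_0$, because they can be applied under $P(\cdot\mid A')$ for every $A'\in\mathcal F_0$ of positive probability.

**Lemma 4.** *Let $u$ be a local solution on $[0,\tau]\times B_2$, with $\tau\le1$. Let $\ell$ be $\mathcal F_0$-measurable, with $\ell\ge0$ unless $B_2\subset O$. For $\Lambda\ge1$ put $A=\{u\le\ell+\Lambda\text{ on }[0,\tau]\times B_2\}$.*

(i) *If $\tau>1/2$, then for every $\nu>0$,*
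$$P\Big(A,\ |\{u>\ell\}|\le\nu,\ \sup_{[1/2,\tau]\times B_1}u>\ell+1\Big)\le C\nu^{1/(d+2)}.$$

(ii) *If $u_0\le\ell$ on $B_2$, then for every $p>0$,*
$$P\Big(A,\ \sup_{[0,\tau]\times B_1}u>\ell+1\Big)\le C_p\tau^p.$$

*The constants depend only on $d,K,\lambda,\Lambda$ and $p$.*

*Proof.* Let $\ell_n=\ell+1-2^{-n}$ and $\mathcal C_n=[\tau_n,\tau]\times B_{1+2^{-n}}$, where $\tau_n=(1-2^{-n})/2$ in (i) and $\tau_n=0$ in (ii). Let $y_n(t)$ be the measure of the part of $\{u>\ell_n\}\cap\mathcal C_n$ before time $t$. Put
$$\varsigma=\tau\wedge\inf\{t:\|(u_t-\ell-\Lambda)_+\|>0\},$$
so that $\varsigma=\tau$ on $A$.

Choose a product cutoff $\zeta$ equal to $1$ on $\mathcal C_{n+1}$ and $0$ off $\mathcal C_n$, with $|\nabla\zeta|^2+|\partial_t\zeta|\le C4^n$. In (i) it vanishes at time $\tau_n$, and in (ii) it is independent of time. With $z=(u-\ell_n)_+$, we have $\zeta z=0$ at time zero in both cases.

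Before $\varsigma$ we have $z\le\Lambda\mathbf 1_{\{z>0\}}$. So (F2), parabolicity and Young's inequality give, for $t\le\varsigma$,
$$\|\zeta z_t\|^2+\lambda\int_0^t\|\zeta\nabla z\|^2\le C4^ny_n(t)+M_t,$$
$$\langle M\rangle_t\le C\sup_{s\le t}\|\zeta z_s\|^2\Big(\int_0^t\|\zeta\nabla z\|^2+y_n(t)\Big).$$
After localization, first take expectations to bound the gradient term, and then use Davis' inequality to bound the supremum. For every stopping time $\varsigma'\le\varsigma$ this gives
$$\mathbb E\,\mathcal E_n(\varsigma')\le C4^n\,\mathbb E\,y_n(\varsigma'),\qquad \mathcal E_n(t):=\sup_{s\le t}\|\zeta z_s\|^2+\int_0^t\|\nabla(\zeta z)\|^2. \tag{7}$$

On the set measured by $y_{n+1}$ we have $\zeta z\ge2^{-n-1}$. Chebyshev's inequality and the parabolic embedding into $L^{2(d+2)/d}$ therefore give
$$y_{n+1}\le4^{n+1}\tau\,\mathcal E_n,\qquad y_{n+1}^{d/(d+2)}\le C4^n\mathcal E_n. \tag{8}$$
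Stop when $y_n$ exceeds $\nu$, and use (7), the second bound in (8) and Markov's inequality:
$$P\big(y_n(\varsigma)\le\nu,\ y_{n+1}(\varsigma)>\nu^{1+1/d}\big)\le C16^n\nu^{1/(d+2)}.$$
For $\nu\le1/2$, apply this at the indices $n+i$ with thresholds $\nu^{(1+1/d)^i}$, and sum over $i\ge0$. We obtain
$$P\big(y_n(\varsigma)\le\nu,\ \lim_my_m(\varsigma)>0\big)\le C_n\nu^{1/(d+2)}. \tag{9}$$
For $\nu>1/2$ this bound is trivial. Taking $n=0$ proves (i).

For (ii), (7) and the first bound in (8) give $\mathbb E\,y_n(\varsigma)\le C_n\tau^n$ by induction. Hence $P(y_n(\varsigma)>\tau^{n/2})\le C_n\tau^{n/2}$. Now use (9) with $\nu=\tau^{n/2}$ and $n$ large. ∎

**Lemma 5.** *Given $\theta',\varepsilon\in(0,1)$, there is $\delta=\delta(d,K,\lambda,\theta',\varepsilon)\in(0,1/10)$ with the following property. Let $u$ be a local solution on $[0,\tau]\times B_R$, where $R\in\{4,8\}$, $3/4\le\tau\le1$ and $|f|,|g|\le K\delta$. Let $\ell$ be $\mathcal F_0$-measurable, with $\ell\le-1/2$ unless $B_R\subset O$. If $|\{u_0\ge\ell+1/2\}|\ge\theta'|B_R|$, then*
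$$P\Big(u\ge\ell\text{ on }[0,\tau]\times B_R,\ \inf_{B_1}u_\tau<\ell+\delta\Big)\le\varepsilon.$$

*Proof.* The function $\phi(s)=1-(1-2s)_+^3$ is concave and $C^2$, and $2s\le\phi(s)\le6s$ on $[0,1/2]$. For $z\ge\ell$ put $H(z)=-\log\phi(z-\ell+\delta)$, and extend $H$ to a $C^2$ function on $\mathbb R$ with bounded second derivative. With $L=\log\frac1{2\delta}$, on $[\ell,\infty)$ we have
$$0\le H\le L,\qquad (H')^2\le H''\le C\delta^{-2}.$$
Also $H=0$ on $[\ell+1/2,\infty)$, and $H\ge L-\log15$ on $[\ell,\ell+4\delta]$.

Choose a ball $B'$ with $B_2\subset B'\Subset B_R$ and $|B'|\ge(1-\theta'/2)|B_R|$. Take a cutoff $0\le\zeta\le1$ in $C_c^\infty(B_R)$ equal to $1$ on $B'$. On the event $A=\{u\ge\ell\text{ on }[0,\tau]\times B_R\}$, (F2) gives
$$\int\zeta^2H(u_t)+\frac\lambda2\int_0^t\|\zeta\nabla H(u)\|^2\le(1-\theta')|B_R|L+C+M_t,$$
$$\langle M\rangle_t\le C\int_0^t\|\zeta\nabla H(u)\|^2+C.$$
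These constants do not depend on $\delta$, because $|f|,|g|\le K\delta$.

For $c_0,x>0$, the exponential supermartingale inequality gives $P(\sup_t(M_t-c_0\langle M\rangle_t)>x)\le e^{-2c_0x}$. Choose $c_0$ small. Then on $A$, outside an event of probability $\varepsilon/2$, we have for all $t$
$$\int_{B'}H(u_t)+\frac\lambda4\int_0^t\!\!\int_{B'}|\nabla H(u)|^2\le(1-\theta')|B_R|L+C_\varepsilon.$$
In particular, the mean of $H(u_t)$ over $B'$ is at most $(1-\theta'/2)L+C_\varepsilon$. For large $L$, the function $H(u_t)$ exceeds this mean by at least $\theta'L/4$ on $\{u_t<\ell+4\delta\}$. Poincaré's inequality now yields
$$\big|\{u<\ell+4\delta\}\cap([0,\tau]\times B_2)\big|\le C/L.$$

Apply Lemma 4(i) to $-u/\delta$, with level $-\ell/\delta-4$ and $\Lambda=4$. This level is nonnegative when $\ell\le-1/2$. Outside a further event of probability $CL^{-1/(d+2)}$, we get $u\ge\ell+3\delta$ on $[1/2,\tau]\times B_1$. Take $\delta$ small. ∎

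The decay of oscillation provided by Lemma 5 can fail at any given scale. The next lemma shows that, relative to an oscillation profile $R^\alpha$, a failure costs only the $\alpha$-th power of a random variable whose moments are bounded *independently of $\alpha$*.

**Lemma 6.** *Let $u$ be a local solution on $[s,s']\times B_1$ with $|u|\le1$. Let $r=2^{-J}$ with $J\ge3$, put $R_j=2^jr$, and assume $s'-s\le r^2$. Let $\alpha\in(0,1]$, and let $N\ge2/\alpha$ be $\mathcal F_s$-measurable with*
$$\operatorname{osc}_{B_{R_j}}u_s\le NR_j^\alpha\qquad(0\le j\le J).$$

(i) *There is an $\mathcal F_{s'}$-measurable $\xi\ge1$, with $\mathbb E[\xi^p\mid\mathcal F_s]\le C_p=C_p(d,K,\lambda)$ for every $p>0$, such that*
$$\operatorname{osc}_{[s,s']\times B_{R_j}}u\le N(\xi R_j)^\alpha\qquad(0\le j\le J).$$

(ii) *Given $\varepsilon,h\in(0,1)$, there is $\alpha_0=\alpha_0(d,K,\lambda,\theta,\varepsilon,h)>0$ such that, if $\alpha\le\alpha_0$ and $s'-s\ge3r^2/4$, then*
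$$P\big(\operatorname{osc}_{B_r}u_{s'}>N(hr)^\alpha\mid\mathcal F_s\big)\le2\varepsilon.$$

*Proof.* (i) For all $j\ge0$ put $L_j=NR_j^\alpha$ and $e_j=L_{j+1}-L_j$. Then $e_j\le e_{j+1}\le2e_j$. For $j\le J$ we also have $e_j\ge N\alpha(\log2)R_j\ge R_j$.

We construct $\mathcal F_s$-measurable closed intervals $I_0\subset I_1\subset\cdots$ with $|I_j|=L_j$. For $j\ge J$ take $I_j=[-L_j/2,L_j/2]$, which contains $[-1,1]$. For $j<J$, going downwards, take the leftmost subinterval of $I_{j+1}$ of length $L_j$ that contains the essential range of $u_s$ on $B_{R_j}$.

Let $I_j^+=I_{j+1}+[-e_j,e_j]$, so that $|I_j^+|\le L_{j+3}$. Put
$$A_j=\{u\in I_j^+\text{ on }[s,s']\times(B_{R_j}\cap B_1)\}.$$
The event $A_j$ is certain for $j\ge J-1$.

Let $j\le J-2$ and $m=\max I_{j+1}$. On $B_{2R_j}$ we have $u_s\le m$. On $A_{j+1}$ we also have
$$u\le m+2e_{j+1}\le m+4e_j\quad\text{on }[s,s']\times B_{2R_j}.$$
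If $B_{2R_j}\not\subset O$, then $0\in I_{j+1}$ by (6), so $m\ge0$. Therefore Lemma 4(ii) applies to $u/e_j$ rescaled by $R_j$, with $\Lambda=4$ and $\tau\le4^{-j}$. The same holds for $-u$. Hence
$$P(A_{j+1}\setminus A_j\mid\mathcal F_s)\le C_p4^{-jp}.$$

Let $j_*$ be the least $j\ge0$ such that $A_i$ holds for all $i\ge j$. Then
$$P(j_*>j\mid\mathcal F_s)\le C_p4^{-jp}. \tag{10}$$
The oscillation of $u$ on $[s,s']\times B_{R_j}$ is at most $|I^+_{j\vee j_*}|\le L_{j+j_*+3}$. So $\xi=2^{j_*+3}$ has the required properties.

(ii) By (10), we can choose $j_0\ge3$, independent of $\alpha,r,N$, with $P(A_{j_0}^c\mid\mathcal F_s)\le\varepsilon$. Put $I=I_{j_0}^+$. We make an $\mathcal F_s$-measurable choice between $(u,I)$ and $(-u,-I)$ as follows.

- If $B_{4r}\subset O$, arrange that $u_s$ is at least the midpoint of $I$ on at least half of $B_{4r}$. Take $R=4$.
- Otherwise, arrange that the midpoint of $I$ is at most $0$. By (6), $u_s=0$ on a proportion at least $2^{-d}\theta$ of $B_{8r}$. Take $R=8$.

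Let $\delta$ be given by Lemma 5 for $\theta'=2^{-d}\theta$. If $\alpha\le\delta$, then $|I|\ge Nr^\alpha\ge r/\delta$, so Lemma 5 applies to $u/|I|$ rescaled by $r$. With conditional probability at least $1-2\varepsilon$ we obtain
$$\operatorname{osc}_{B_r}u_{s'}\le(1-\delta)|I|\le(1-\delta)2^{(j_0+3)\alpha}Nr^\alpha.$$
Since $\delta$ and $j_0$ do not depend on $\alpha$, this is at most $N(hr)^\alpha$ for all small $\alpha$. ∎

**Proof of Theorem 3.**

*Reduction.* Replace $u,f,g$ by zero on the $\mathcal F_0$-event $\{\|u_0\|_\infty>\Lambda\}$. After the stopping time $\inf\{t:\|(|u_t|-\Lambda)_+\|>0\}$, continue $u$ as the solution of $\partial_tu=\lambda\Delta u$ in $O\cap B$ with zero Dirichlet data. The result is a local solution bounded by $\Lambda$, and it agrees with $u$ on $\{\|u\|_\infty\le\Lambda\}$.

Divide by $\Lambda$ and absorb $cu,\mu u$ into $f,g$, doubling $K$. We may thus assume $|u|\le1$ and $c=\mu=0$.

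*Choice of constants.* Put $q=d+5$, and let $C_{2q}$ be as in Lemma 6(i). Choose, in this order:

1. a dyadic $h\le1/8$ with $2C_{2q}^{1/2}\le h^{-1}$;
2. $\varepsilon_1=h^{2q}/2$;
3. $\alpha\le\alpha_0(d,K,\lambda,\theta,\varepsilon_1,h)$, and $p=q/\alpha$.

*Iteration.* Fix $(t_*,x_*)\in\mathcal C$. After a translation, and a rescaling that does not depend on this point, $x_*=0$ and $u$ is a local solution on $[t_*-1,t_*]\times B_1$. For $n\ge1$ put $r_n=h^n$, $t_n=t_*-r_n^2$ and
$$N_n=\frac2\alpha\vee\max\big\{R^{-\alpha}\operatorname{osc}_{B_R}u_{t_n}:\ R\in[r_n,1]\text{ dyadic}\big\}.$$
The variable $N_1$ is bounded by a constant.

Apply Lemma 6 on $[t_n,t_{n+1}]$. Let $\xi_n$ be the variable from (i) and $E_n$ the exceptional event from (ii). Radii $R\ge r_n$ contribute at most $N_n\xi_n^\alpha$ to $N_{n+1}$. Radii in $[hr_n,r_n]$ contribute at most $N_n$ off $E_n$, and at most $N_n(\xi_n/h)^\alpha$ on $E_n$. Thus
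$$N_{n+1}^p\le N_n^p\,\xi_n^q\,(1+h^{-q}\mathbf 1_{E_n}).$$
By the Cauchy–Schwarz inequality,
$$\mathbb E[N_{n+1}^p\mid\mathcal F_{t_n}]\le C_{2q}^{1/2}\big(1+h^{-q}\sqrt{2\varepsilon_1}\big)N_n^p\le h^{-1}N_n^p.$$
So $\mathbb EN_n^p\le C/r_n$. Now apply Lemma 6(i) on $[t_n,t_*]$. First for $r=r_n$, and then for all small $r$, we obtain
$$\mathbb E\big(\operatorname{osc}_{[t_*-r^2,t_*]\times B_r(x_*)}u\big)^p\le Cr^{q-1}=Cr^{d+4}. \tag{11}$$

*Conclusion.* Let $W(r)$ be the essential modulus of continuity of $u$ on $\mathcal C$. For small $r$, there are $Cr^{-d-2}$ cylinders as in (11), of radius $3r$, such that any two points of $\mathcal C$ within distance $r$ lie in one of them. Hence $\mathbb EW(r)^p\le Cr^2$. Summing over small dyadic $r$,
$$\mathbb E[u]_{1/p;\mathcal C}^p\le C+C\sum_r r^{-1}\,\mathbb EW(r)^p\le C.$$
Take $\kappa=1/p$. ∎

**Remark.** The proof works for every sufficiently small $\alpha$, so arbitrarily high moments are available with smaller exponents.

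If $u_0$ is bounded in $C^{\alpha_1}(B)$, the estimate extends to $\varepsilon=0$, with $\kappa$ depending also on $\alpha_1$ and $C$ also on this bound. To see this, take $\alpha\le\alpha_1$ and $t_n=(t_*-r_n^2)_+$. Then $N_n\le C$ while $t_n=0$. At the single step with $t_n=0<t_{n+1}$, use only the bound $N_{n+1}\le N_n(\xi_n/h)^\alpha$.

## 4. Proof of Theorem 1(a)

Let $\Theta^n\in\mathcal A$ be regular, with any admissible choices of $\rho^n$, and write $Q^n=Q_{\Theta^n}$. Define
$$\pi_n(\varepsilon,\delta)=\sup_{t,x}Q^{n,t,x}\Big(\sup_{s\ge(t-\delta)_+}|Z_s-Z_t|\ge\varepsilon\Big).$$
We say that (T) holds if
$$\lim_{\delta\to0}\sup_n\mathbb E\,\pi_n(\varepsilon,\delta)=0\qquad\text{for every }\varepsilon>0. \tag{T}$$
Call $\Theta$ *conservative* if $c,\mu,f,g$ vanish. In that case $\Phi=G=0$. Fix a closed period cell $\Pi$.

**Lemma 7.** *If (T) holds, then $S(Q^n)$ is bounded in probability. If in addition the $\Theta^n$ are conservative, then for every $\varepsilon'>0$ there is a compact set $\mathcal K$ of path laws such that, for all $n$,*
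$$P\big(Q^{n,t,x}\in\mathcal K\text{ for all }t\in[0,T],\ x\in\Pi\big)\ge1-\varepsilon'.$$

*Proof.* Let $\tau_0=t$, and let $\tau_{i+1}$ be the first backward time at which the path restarted at $\tau_i$, as in (5), has moved by $\varepsilon$. Let $\mathcal N$ be the number of completed steps.

Given the preceding steps, the next one is completed within time $\delta$ with probability at most $\pi_n(\varepsilon,\delta)$. At most $T/\delta$ steps last longer than $\delta$. Therefore
$$Q^{n,t,x}(\mathcal N\ge j)\le2^j\pi_n(\varepsilon,\delta)^{j-T/\delta}\qquad(j>T/\delta).$$

For $\varepsilon=1$ we have $\sup|\Phi|\le\mathcal N+1$ and $\sup|G|\le e^{\mathcal N+1}$. So $S(Q^n)\le C(T,\delta)$ on the event $\{\pi_n(1,\delta)\le e^{-3}\}$. With (T), this proves the first claim.

Now suppose the $\Theta^n$ are conservative. If every completed step lasts longer than $\delta'$, then the modulus of continuity of $X$ at $\delta'$ is at most $4\varepsilon$. Hence
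$$Q^{n,t,x}\Big(\sup_{|s-s'|\le\delta'}|X_s-X_{s'}|>4\varepsilon\Big)\le1\wedge\Big(2^j\pi_n(\varepsilon,\delta)^{j-T/\delta}+j\pi_n(\varepsilon,\delta')\Big).$$
Choosing $\delta$, then $j$, then $\delta'$ makes the expectation of the right side arbitrarily small, uniformly in $n$. By the Arzelà–Ascoli theorem, there are compact sets of paths $\mathcal S_l$ with
$$\sup_n\mathbb E\sup_{t,\ x\in\Pi}Q^{n,t,x}(\mathcal S_l^c)\le4^{-l}.$$
Take $\mathcal K=\{\nu:\nu(\mathcal S_l^c)\le2^{-l}\text{ for all }l\ge l_0\}$ with $l_0$ large. ∎

**Proposition 8.** *If the $\Theta^n$ are regular and conservative and converge in $\mathcal A$, then (T) holds and $Q^n$ converges in probability in $\mathcal M$.*

*Proof.*

*Step 1: property (T).* Fix $\varepsilon\in(0,1)$ and $r\le1$ small compared with the periods. Cover $\mathbb T$ by finitely many balls $B_r(y)$. For each of them choose $\varphi\in C(\mathbb T;[0,1])$ equal to $0$ on $B_{2r}(y)$ and to $1$ outside $B_{3r}(y)$.

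By (F4), $Q^{n,t,x}[\varphi(X_s)]$ solves (1) for $t\ge s$ and takes values in $[0,1]$. Divide it by $\varepsilon$, rescale by $r$, and apply Lemma 4(ii) with $\ell=0$ and $\Lambda=1/\varepsilon$. For small $\delta$, this function is at most $\varepsilon$ on $[s,(s+2\delta)\wedge T]\times B_r(y)$, except with probability $C(r,\varepsilon)\delta^2$.

Sum over $y$ and over $s\in\delta\mathbb Z\cap[0,T]$. Outside an event of probability $C\delta$,
$$Q^{n,t,x}\big(\operatorname{dist}_{\mathbb T}(X_s,x)\ge4r\big)\le\varepsilon\qquad\text{for all }x,\ s\in\delta\mathbb Z\cap[0,T],\ 0\le t-s\le2\delta. \tag{12}$$

Given $t$, let $s$ be the largest grid point not exceeding $(t-\delta)_+$. Let $\tau$ be the first backward time with $|X_\tau-x|=8r$. If $\tau$ exists and $\tau\ge s$, then $X_s$ is at torus distance at least $4r$ from $x$ or from $X_\tau$. So (12) and the strong Markov property imply $\pi_n(8r,\delta)\le2\varepsilon$. This proves (T).

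*Step 2: finite-dimensional distributions.* Let $\Psi=\prod_{i=1}^l\varphi_i(X_{s_i})$, with $0\le s_1<\dots<s_l<T$ and $\varphi_i\in C(\mathbb T)$. For $t\ge s_l$ put $u^n_t(x)=Q^{n,t,x}[\Psi]$.

By the Markov property and (F4), $u^n$ is obtained by solving (1) between consecutive times $s_i$ and multiplying by $\varphi_i$ at time $s_i$. By (F1), it converges in $L^2(\Omega\times[s_l,T]\times\mathbb T)$.

The $u^n$ are uniformly bounded. By Theorem 3, their Hölder norms on $[s_l+\delta,T]\times\mathbb T$ are bounded in probability for each small $\delta>0$. Hence they converge uniformly on that set, in probability.

*Step 3: path laws.* Fix $\varepsilon>0$ and a set $\mathcal K$ from Lemma 7. Consider the quadruples $(t,x,\nu,\nu')\in[0,T]\times\Pi\times\mathcal K^2$ such that $\nu$ and $\nu'$ are carried by paths with $X=x$ on $[t,T]$ and $\Phi=G=0$, and are at distance at least $\varepsilon$. They form a compact set.

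Such a law is determined by the finite-dimensional distributions, at times before $t$, of the projection of $X$ to $\mathbb T$. So at every point of this compact set, some continuous function
$$\chi(t)\big(\nu[\Psi]-\nu'[\Psi]\big),\qquad\chi\in C_c((s_l,T]),$$
is nonzero. By compactness, there are finitely many such functions whose largest absolute value is bounded away from zero on the whole set.

By Step 2, each of these functions evaluated at $(t,x,Q^{n,t,x},Q^{m,t,x})$ tends to zero as $n,m\to\infty$, uniformly in $(t,x)$ and in probability. Thus
$$\limsup_{n,m\to\infty}P\big(\operatorname{dist}(Q^n,Q^m)>\varepsilon\big)\le2\varepsilon'.$$
Since $\varepsilon'$ is arbitrary and $\mathcal M$ is complete, the claim follows. ∎

**Proposition 9.** *Proposition 8 holds without the assumption that the $\Theta^n$ are conservative.*

*Proof.* We turn the lower-order terms into two extra space variables $z=(z^1,z^2)$, with derivatives $\partial'_1,\partial'_2$. We omit the index $n$ where possible.

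*The enlarged equation.* Fix $h\in(0,1]$, $R\ge1$, and a smooth periodic $\chi$ equal to the identity on $[-R-2,R+2]$. Define the $\mathbb R^2$-valued functions
$$\mathsf N^k=(\mu^k,\ \mu^k\chi(z^2)+g^k),\qquad \mathsf F=(c-\tfrac12|\mu|^2,\ c\chi(z^2)+f).$$
On a $(d+2)$-dimensional torus, consider the conservative equation with noise vector fields $\tilde\sigma^k=(\sigma^k,-\mathsf N^k)$ and operator
$$\begin{aligned}\tilde L={}&\partial_i(a^{ij}\partial_j)+(b^i-\sigma^{ik}\mu^k)\partial_i-\sigma^{ik}\mathsf N^{lk}\partial'_l\partial_i\\&+\tfrac12(\mathsf N^{lk}\mathsf N^{mk}+h^2\delta^{lm})\partial'_l\partial'_m+(\mathsf N^{mk}\partial'_m\mathsf N^{lk}-\mathsf F^l)\partial'_l .\end{aligned}$$

Moving $\partial'_l$ to the left in the second-order terms puts $\tilde L$ in divergence form, *without differentiating any coefficient in $x$*. Its leading matrix $\tilde a$ satisfies
$$\tilde a+\tilde a^*-\tilde\sigma\tilde\sigma^*=\tilde\rho\tilde\rho^*,\qquad\tilde\rho=\operatorname{diag}(\rho,hI_2).$$
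For fixed $h$ and $R$, the enlarged coefficients are therefore bounded and parabolic uniformly in $n$, and they converge in measure. So Proposition 8 applies to the backward characteristics $\tilde X$ of the enlarged equations. We start these from $(t,(x,0,0))$.

*Comparison of characteristics.* By (2), the enlarged forward flow consists of $Y$ and
$$dz=(\mathsf F-\sigma^{ik}\partial_i\mathsf N^k)(Y,z)\,dt+\mathsf N^k(Y,z)\,dw^k-h\,d\tilde w.$$
Here $\tilde w$ is a new two-dimensional Wiener process, which we include in $\hat P$.

If $\chi$ is replaced by the identity, this system is linear in $z$. Comparing with (3), its trajectory through $(x,0,0)$ at time $t$ is
$$\Xi_s+h\Big(0,\ \tilde w^1_t-\tilde w^1_s,\ e^{-\Phi_s}\!\int_s^te^{\Phi_r}d\tilde w^2_r\Big),\qquad\Xi_s:=(X_s,-\Phi_s,-e^{-\Phi_s}G_s).$$
Given $(\omega,\hat w)$, the integral is a Wiener integral. This holds for all $(t,x)$ off a single null set of $(\omega,\hat w)$, because it holds for $\int\eta_r(y)^{-1}d\tilde w^2_r$ at rational $y$, and then at all $y$ by continuity.

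Let $\tau_R$ be the first backward time at which the last two coordinates of $\Xi$ have norm $R$, or $0$ if there is none. On $[\tau_R,t]$ we have $|\Phi|\le R$. Doob's inequality and locality (F3) show that almost surely, for all $t,x$ and $\varepsilon\le1$,
$$\hat P\Big(\sup_{s\ge\tau_R}|\tilde X_s-\Xi_s|>\varepsilon\Big)\le C(R,T)\,h^2\varepsilon^{-2}. \tag{13}$$

*Property (T).* Take $R=1$ and $\varepsilon\le1/2$. If $\Xi$ moves by $2\varepsilon$ within time $\delta$, then either $\tilde X$ moves by $\varepsilon$ within that time, or the event in (13) occurs. Letting $\delta\to0$ and then $h\to0$ gives (T) with $\Xi$ in place of $Z$.

The map taking $Z_s$ to $\Xi_s$ is a continuous involution. It fixes each $(x,0,0)$ and commutes with translations in $x$. So (T) holds for $Z$, and $S(Q^n)$ is bounded in probability by Lemma 7.

*Convergence.* Markov's inequality gives $\hat P(\tau_R>0)\le2S(Q^n)/R$. By (13), the distance between the laws of $\Xi^n$ and $\tilde X^n$ is therefore at most
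$$\varepsilon+2C(R,T)h^2\varepsilon^{-2}+4S(Q^n)/R,$$
uniformly in $(t,x)$. Choosing $\varepsilon$, then $R$, then $h$ makes this small in probability, uniformly in $n$.

The laws of $\tilde X^n$ converge for fixed $h$ and $R$. Hence the laws of $\Xi^n$ are Cauchy in probability in $\mathcal M$. The involution acts continuously on $\mathcal M$, so $Q^n$ converges. ∎

**Proof of Theorem 1(a).** Mollification in $x$ preserves $\mathcal A$, by Jensen's inequality. So regular tuples are dense. Define $Q_\Theta$ as the limit given by Proposition 9.

Interlacing two approximating sequences shows that the limit depends neither on the sequence nor on the choices of $\rho^n$. It also shows that the limit agrees with the original definition for regular $\Theta$. A diagonal argument gives continuity on $\mathcal A$, and density gives uniqueness.

Pass to a subsequence with $Q^n\to Q_\Theta$ almost surely. Since $S(Q^n)$ is bounded in probability, Fatou's lemma gives
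$$S(Q_\Theta)\le\liminf_nS(Q^n)<\infty\quad\text{a.s.} \tag{14}$$
The Markov identity at a deterministic time, tested on bounded Lipschitz functions, passes to the limit because the convergence is uniform in the starting point. The strong Markov property then follows as in (F3). ∎

## 5. Proof of Theorem 1(b) and (c)

Write $Q=Q_\Theta$. In Steps 1–4 we assume that $\psi$ is continuous in $x$.

**Step 1: soft killing.** Let $V\ge0$ be smooth on $\mathbb T$. Put $q_s=\exp(-\int_s^tV(X_r)\,dr)$, and let $\mathsf m$ be the probability measure on $[0,t]$ with distribution function $q$. Define
$$v^V_t(x)=Q^{t,x}\Big[\psi(X_0)e^{\Phi_0}q_0+\int_{[0,t]}G_s\,\mathsf m(ds)\Big]. \tag{15}$$
The integrand is jointly continuous in $t$ and the path, and it is uniformly integrable by (14). So $v^V$ is continuous, and
$$|v^V|\le\Lambda_*:=(1+\|\psi\|_\infty)S(Q)^{1/2}<\infty. \tag{16}$$
We claim that $v^V$ solves (1) on all of $\mathbb T$, with $c-V$ in place of $c$.

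Suppose first that $\Theta$ is regular. The process $A=U/\eta$ satisfies
$$dA=\eta^{-1}\big[(\bar f-\mu^kg^k)(Y)\,dt+g^k(Y)\,dw^k\big].$$
Evaluate $q$ along $Y(y)$. Replacing $c$ by $c-V$ leaves $Y$ unchanged and replaces $\eta_t$ by $\eta_tq_0$. It replaces $U_t$ by
$$\eta_tq_0\int_0^te^{\int_0^sV(Y_r)\,dr}\,dA_s=\int_{[0,t]}\eta_t(A_t-A_s)\,\mathsf m(ds).$$
This is integration by parts, and it holds for all $(t,y)$ by continuity. Since $G_s=\eta_t(A_t-A_s)$ at $y=Y_t^{-1}(x)$, the claim is (F4).

For general $\Theta$, take regular $\Theta^n\to\Theta$. Along a subsequence, almost surely $Q^n\to Q$, and the corresponding solutions converge in $C([0,T];L^2)$ by (F1). For almost every $\omega$, (14) provides a further subsequence along which $S(Q^n)$ is bounded. Along it, the expressions (15) converge boundedly at every $(t,x)$, by uniform integrability. This proves the claim.

**Step 2: the limit on paths.** Let $F_j=\{x:\operatorname{dist}(x,\mathbb T\setminus D)\ge1/j\}$, with $F_j=\mathbb T$ if $D=\mathbb T$. Choose a smooth $V_j\ge0$ whose zero set is exactly $F_j$, and put $v^{j,m}=v^{mV_j}$. Define $\gamma_j$ as $\gamma$, with $F_j$ in place of $D$.

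Fix $t>0$ and any continuous path. As $m\to\infty$, we have $q_s\to\mathbf 1_{\{X[s,t]\subset F_j\}}$ for every $s<t$. So $\mathsf m$ converges weakly to the point mass at $\gamma_j$.

Every compact subset of $D$ lies in some $F_j$. Therefore, as $j\to\infty$,
$$\gamma_j\downarrow\gamma,\qquad\mathbf 1_{\{X[0,t]\subset F_j\}}\uparrow\mathbf 1_{\{X[0,t]\subset D\}}.$$
Dominated convergence now shows that almost surely, at every point of $(0,T]\times\mathbb T$,
$$v^j:=\lim_mv^{j,m}\ \text{ exists},\qquad v=\lim_jv^j. \tag{17}$$

**Step 3: the limit in the equation.** The energy estimate gives
$$\mathbb E\int_0^T\|v^{j,m}_t\|_{H^1(\mathbb T)}^2\,dt+m\,\mathbb E\int_0^T\!\!\int_{\mathbb T}V_j|v^{j,m}|^2\,dx\,dt\le C,$$
with $C$ independent of $j$ and $m$. Hence both limits in (17) are also weak limits among the predictable elements of $L^2(\Omega\times[0,T];H^1(\mathbb T))$.

The same estimate shows that $v^j=0$ almost everywhere outside the compact set $F_j\subset D$. So $v^j$, and hence $v$, belongs to $L^2(\Omega\times[0,T];H^1_0(D))$.

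For $\varphi\in C_c^\infty(D)$ and large $j$, we have $V_j\varphi=0$. Thus $v^{j,m}$ satisfies the weak form of (1) tested against $\varphi$. Both sides of that identity are continuous affine maps into $L^2(\Omega\times[0,T])$, so it survives both weak limits. By (F1), $v=u$ almost everywhere in $(\omega,t,x)$.

**Step 4: continuity.** Let $B\Subset D$ be a ball, and let $\mathcal C$ be as in Theorem 3. For large $j$, the potential $V_j$ vanishes on $B$. Then $v^{j,m}$ is a local solution of (1) on $[0,T]\times B$, with $O=\mathbb R^d$. By (16) and Theorem 3,
$$\mathbb E\Big[\mathbf 1_{\{\Lambda_*\le\Lambda\}}[v^{j,m}]_{\kappa;\mathcal C}^{1/\kappa}\Big]\le C\Lambda^{1/\kappa},$$
uniformly in $j$ and $m$.

The functions $v^{j,m}$ are continuous, so these are pointwise seminorms. Since (17) holds at every point, the pointwise seminorm of $v$ satisfies
$$[v]_{\kappa;\mathcal C}\le\liminf_j\liminf_m\,[v^{j,m}]_{\kappa;\mathcal C}.$$
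The right side is almost surely finite by Fatou's lemma. Using countably many cylinders, we conclude that $v$ is almost surely locally $\kappa$-Hölder on $(0,T]\times D$.

Since $v$ is also bounded, $t\mapsto v_t$ is continuous in $L^2(D)$ for $t>0$. Hence $v_t=u_t$ for all $t>0$. At $t=0$, formula (4) gives $\psi$ on $D$.

**Step 5: measurable initial data.** Both $u$ and $v$ are affine in $\psi$, and (b) holds for $\psi=0$. So the bounded $\psi$ for which (b) holds form a vector space.

This space is closed under bounded pointwise convergence. Indeed, the solutions converge by (F1), the expressions (4) converge at every point under a common bound (16), and the argument of Step 4 applies. The space contains all bounded $\mathcal F_0$-measurable $\psi$ that are continuous in $x$. The monotone class theorem now proves (b).

**Step 6: the boundary.** Suppose $D$ satisfies (6). Extended by zero, $u$ is a local solution on every ball with $O=D$, and $|u|\le\Lambda_*$. By Theorem 3, it has a version that is Hölder on $[\varepsilon,T]\times\mathbb T$ for every $\varepsilon>0$.

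This version equals $v$ on $D$, by (b). It vanishes almost everywhere outside $D$, hence everywhere outside $D$ by (6). Formula (4) also vanishes for $x\notin D$, since then $\gamma=t$. This proves (c). ∎

## 6. Proof of Corollary 2

**Reductions.** Periodize the coefficients and data in a large torus. Append to $\rho$ the columns of $\zeta I$, where $\zeta$ is smooth, vanishes near $\bar D$, and equals $1$ outside the neighbourhood in which ellipticity is assumed. The equation is now uniformly parabolic on $\mathbb T$.

The solution in $D$ is unchanged. By locality (F3), so is the characteristic on $[\gamma,t]$, where $X$ stays in $\bar D$. By localization with $\mathcal F_0$-events and $(\mathcal F_t)$-stopping times, we may also assume that
$$|\psi|^2_{C^\alpha}+\int_0^T\big(|f_t|^2_{C^\alpha}+|g_t|^2_{C^{1+\alpha}}\big)\,dt$$
is bounded by a constant.

**Bounded free terms.** Suppose first that $|f_t|_{C^\alpha}+|g_t|_{C^{1+\alpha}}$ is bounded. Mollify $\rho,\sigma,b,c,\mu,f,g$ and write the equations in divergence form. For large $n$, this gives regular tuples in a fixed class $\mathcal A$, converging uniformly to the tuple $\Theta$ of our equation.

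The coefficients of (2)–(3) converge uniformly. Those of (2) are uniformly Lipschitz, and those of (3) are uniformly Hölder. By the Gronwall and Burkholder–Davis–Gundy inequalities and Kolmogorov's criterion,
$$(Y^n,\log\eta^n,U^n)\to(Y,\log\eta,U)$$
uniformly in $(t,y)$, in $P\otimes\hat P$-probability.

The maps $(t,y)\mapsto(t,Y_t^n(y))$ and their limit are homeomorphisms commuting with the periods. So their inverses also converge uniformly in probability. The backward characteristics therefore converge uniformly, and $Q_\Theta$ is the law of the characteristics of the original equation. Theorem 1(b) now gives the formula.

**General free terms.** Define $f^{(n)},g^{(n)}$ by setting $f,g$ to zero whenever $|f_t|_{C^\alpha}+|g_t|_{C^{1+\alpha}}>n$. Then
$$\int_0^T\big(|f^{(n)}_t-f_t|^2_{C^\alpha}+|g^{(n)}_t-g_t|^2_{C^{1+\alpha}}\big)\,dt\to0$$
in every $L^p(\Omega)$ with $p<\infty$, while $Y$ and $\eta$ are unchanged. Apply the Burkholder–Davis–Gundy inequality and Kolmogorov's criterion in $y$ to the formula for $A=U/\eta$ in Section 5. This gives
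$$\mathbb E\hat{\mathbb E}\sup_{s,t,x}|G^{(n)}_s-G_s|\to0.$$
Along a subsequence, the right sides of the formula thus converge uniformly, almost surely. The solutions converge in $L^2(\Omega;C([0,T];L^2(D)))$ by the energy estimate. So the limiting right side is the continuous version of $u$.

**The indicator.** For $t>0$, the two indicators differ only on $\{X_0\in\partial D\}$. If $|\partial D|=0$, apply Theorem 1(b) on the whole torus with $\psi=\mathbf 1_{\partial D}$ and $f=g=0$. The solution is zero. Hence, almost surely, $\hat P(X_0\in\partial D)=0$ for all $t>0$ and all $x$. ∎
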